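\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\GW}{\mathbf{GW}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\dquot}{/\!\!/}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\aut}{aut}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gr}{Gr}
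\DeclareMathOperator{\Match}{Match}
\DeclareMathOperator{\sig}{sig}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\tDiff}{\widetilde{\Diff}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Automorphisms of non-simply connected manifolds]{Stable rational homology of automorphisms of non-simply connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the rational homology of the classifying spaces of homotopy automorphisms and block diffeomorphisms of $M\#^g S^n\times S^n$ as $g\to\infty$. Here $M$ is a compact oriented manifold with boundary, of dimension $2n\geq 6$ and with arbitrary fundamental group. Unless $(M,\partial M)$ is $(n-1)$-connected, the automorphisms are required to preserve a normal structure.

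The answer is built from bordism, algebraic $K$- and $L$-theory, and the cohomology of $\Out F_r$ with coefficients in spaces of maps from graphs. The case of a disk is due to Berglund and Madsen.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper concerns the homotopy automorphisms $\aut_\partial(M)$ and the block diffeomorphisms $\tDiff_\partial(M)$ of a compact connected oriented smooth manifold $M$ of dimension $d=2n\geq 6$ with non-empty boundary. Put $M_0=M$, and obtain $M_{g+1}$ from $M_g$ by attaching a collar and forming the connected sum with $S^n\times S^n$ in that collar. Automorphisms extend by the identity, and the symbol $M_\infty$ indicates the homotopy colimit of classifying spaces.

For $M=D^{2n}$, Berglund and Madsen \cite[Theorems 1.3, 1.4 and 1.8]{BM} showed that the stable rational cohomology is freely generated by Borel classes and by classes coming from Lie graph homology. We extend both of their calculations to manifolds with any fundamental group.

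Let $B$ be a connected space with fundamental group $\pi$, and put $\ZZ[\Omega B]=C_*(\Omega B;\ZZ)$. We write
$$K_j^+(B)\subseteq K_j(\ZZ[\Omega B])\otimes\QQ$$
for the subspace fixed by the duality involution. Let $\widetilde K^+_j(B)=K_j^+(B)$ for $j\geq 2$, and let $\widetilde K_1^+(B)=\HH_1(\pi;\QQ)$ be the subspace spanned by the units $\pi\subset\ZZ\pi$. For $r\geq2$ the monoid $\aut(\vee^rS^1)$ is equivalent to the discrete group $\Out F_r$, so we may form the hypercohomology groups
$$\cG_j(B)=\bigoplus_{r\geq 2}\mathbb{H}^{\,2n(r-1)-j}\big(\Out F_r;\,C_*(\map(\vee^rS^1,B);\QQ)\big).$$
We say that a space $X$ has \emph{homology generators} $W$ if it admits a rational homology equivalence to $K(W)=\prod_{j>0}K(W_j,j)$. Then $\HH_*(X;\QQ)\cong\Sym(W_{>0})$ as coalgebras. If $W$ has finite type, the cohomology ring is free on the dual of $W_{>0}$.

\begin{theorem}\label{thm:plain}
Suppose that $(M,\partial M)$ is $(n-1)$-connected, and let $\pi=\pi_1(M)$.
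\begin{enumerate}
\item With $B$ the $(n-1)$-st Postnikov section of $M$, the space $B\aut_\partial(M_\infty)$ has homology generators
\begin{equation}\label{eq:aut}
\HH_{*+2n}(B;\QQ)\oplus K^+_*(B)\oplus\cG_*(B)\oplus \big(L_{*+2n}(\ZZ\pi)\otimes\QQ\big).
\end{equation}
\item With $B$ the normal $(n-1)$-type of $M$, the space $B\tDiff_\partial(M_\infty)$ has homology generators
\begin{equation}\label{eq:block}
\HH_{*+2n}(B;\QQ)\oplus \widetilde K^+_*(B)\oplus\cG_*(B).
\end{equation}
\end{enumerate}
\end{theorem}

The normal $(n-1)$-type is the Moore--Postnikov factorization $M\to B\to BSO$ of the normal Gauss map in which the first map is $n$-connected. The hypothesis holds if $M$ has only handles of index at most $n$. Thus every finitely presented group occurs, in each dimension $2n\geq6$.

As in the work of Galatius and Randal-Williams \cite{GRW} on diffeomorphisms, the hypothesis disappears once a structure is fixed. Let $\theta\colon B\to BSG$ classify an oriented stable spherical fibration. A \emph{$\theta$-structure} is a lift $\ell\colon M\to B$ of the Spivak fibration. We extend it to $M_g$ by the standard stable framing of $S^n\times S^n$. Let $B\aut^\theta_\partial(M_g)$ be the component of $\ell$ in the homotopy orbit space of $\aut_\partial(M_g)$ acting on the $\theta$-structures that agree with $\ell$ on the boundary. For $\theta\colon B\to BSO$, define $B\tDiff{}^\theta_\partial(M_g)$ in the same way using stable normal bundles.

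\begin{theorem}\label{thm:theta}
Let $M$ be arbitrary, with an $n$-connected $\theta$-structure $\ell\colon M\to B$.
\begin{enumerate}
\item For $\theta\colon B\to BSG$, the space $B\aut^\theta_\partial(M_\infty)$ has homology generators \eqref{eq:aut}.
\item For $\theta\colon B\to BSO$, the space $B\tDiff{}^\theta_\partial(M_\infty)$ has homology generators \eqref{eq:block}.
\end{enumerate}
\end{theorem}

For $B=*$, the $L$-groups in \eqref{eq:aut} give the Borel classes and $\cG_*$ gives the graph classes of \cite{BM}. For $B=B\pi$ with $\pi$ finite, $\cG_*$ is the cohomology of congruence subgroups of $\Out F_r$, namely the stabilizers of conjugacy classes of homomorphisms $F_r\to\pi$. For $M=S^1\times D^{2n-1}$, both spaces in Theorem \ref{thm:plain} have $\HH^1(GL_2(\ZZ);\QQ[\ZZ^2])$ as a summand of their homology in degree $2n-1$. This summand is infinite dimensional.

The closest earlier results concern simply connected manifolds. Krannich \cite{Kr} improved the stable range of \cite{BM}, Grey \cite{Gr} and Stoll \cite{St} treated sums of certain products $S^k\times S^l$, and Fu and Wu \cite{FW} treated $\#^gS^2\times S^2$. Berglund--Zeman \cite{BZ} and Berglund--Stoll \cite{BS} gave general formulas in terms of arithmetic groups and dg Lie algebras. Homotopy groups of the automorphisms of stabilized solid tori are studied in \cite{BR,LM}. Related constructions with graphs appear in \cite{Ma} for fibrations and in \cite{Bi} for string topology.

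For infinite $\pi$ the mapping class groups are in general not arithmetic, so Borel's vanishing theorem and classical invariant theory are unavailable. Sections \ref{sec:unitary} and \ref{sec:linear} provide a substitute. The polynomial argument there is in the spirit of Scorichenko's method and of \cite{DV,Dj}, where non-degenerate forms over discrete rings are treated. The way we extract tensor coefficients follows Kupers and Randal-Williams \cite{KRW}. Section \ref{sec:lin} compares homotopy automorphisms with automorphisms of chain complexes. Section \ref{sec:graph} adapts Kontsevich's graph complex \cite{Ko,CoV} to local systems on $B$. The theorems are proved in Sections \ref{sec:aut} and \ref{sec:block}.

Our results concern only the limit $g\to\infty$, and we claim no stable range. We do not treat closed, non-orientable or four-dimensional manifolds.

\section{Unitary groups of degenerate forms}\label{sec:unitary}
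In this section we show that a degenerate summand does not affect the stable homology of a unitary group.

Put $\epsilon=(-1)^n$. A \emph{quadratic module} is a left module $\Lambda$ over $\ZZ\pi$ or $\QQ\pi$ with an $\epsilon$-hermitian form $\lambda$, linear in the first variable, and a quadratic refinement $\mu$ as in \cite[\S5]{Wall}. We require neither finiteness nor non-degeneracy, and morphisms need not be injective. The hyperbolic plane is denoted $H$.

The coinvariants $\cE(\Lambda)=(\Lambda\otimes\Lambda)_\pi$ form a non-unital ring with involution that acts on $\Lambda$:
$$(u\otimes v)w=\lambda(w,v)u,\qquad x(u\otimes v)=xu\otimes v,\qquad (u\otimes v)^*=\epsilon\, v\otimes u.$$
For $x=\sum u_i\otimes v_i$, define an element of $\cE(\Lambda)/\{y-y^*\}$ by
\begin{equation}\label{eq:o}
o(x)=x+\sum_{i<j}u_i\otimes\lambda(v_i,v_j)u_j+\sum_iu_i\otimes\mu(v_i)u_i.
\end{equation}
Its symmetrization is $x+x^*+xx^*$, and
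\begin{equation}\label{eq:cocycle}
o(x+y+xy)=o(x)+(1+x)\,o(y)\,(1+x^*).
\end{equation}
Hence the invertible elements $1+x$ with $o(x)=0$ form a group $U(\Lambda)$, functorial in $\Lambda$. For $\Lambda=H^g$ it is Wall's unitary group.

\begin{lemma}\label{lem:hensel}
\begin{enumerate}
\item If $\Lambda'\to\Lambda$ is surjective, then so is $U(\Lambda')\to U(\Lambda)$, and the kernel $J$ of $\cE(\Lambda')\to\cE(\Lambda)$ satisfies $J^3=0$.
\item If $z\in\cE(\Lambda\otimes\QQ)$ satisfies $z^*=-z$ and $z^3=0$, then some positive power of $\exp z$ comes from $U(\Lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The kernel $N$ of $\Lambda'\to\Lambda$ satisfies $\lambda(N,\Lambda')=0$ and $\mu(N)=0$, and $J$ is spanned by $N\otimes\Lambda'$ and $\Lambda'\otimes N$. So $J^2$ lies in the image of $N\otimes N$, which annihilates $\cE(\Lambda')$. Any lift $1+x$ of an element of $U(\Lambda)$ is thus invertible, and $o(x)$ is represented by some $y\in J$. By \eqref{eq:cocycle}, passing to $(1-y)(1+x)$ moves the obstruction into the image of $N\otimes N$. A second such step removes it.

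(2) After scaling, $z$ lifts to an integral element with $z^3=0$. Then $o(2mz+2m^2z^2)$ is a polynomial in $m$ without constant term, and it vanishes rationally. It therefore vanishes for sufficiently divisible $m$.
\end{proof}

\begin{proposition}\label{prop:free}
Let $Z$ be a quadratic module that is free as a module, let $\Lambda=Z\perp H^\infty$, and let $\cL$ be a rational representation of $U(\Lambda)^{ab}$. For all $k\geq0$, the inclusion induces an isomorphism
$$\HH_*\big(U(H^\infty);(H^\infty)^{\otimes k}\otimes\cL\big)\cong\HH_*\big(U(\Lambda);\Lambda^{\otimes k}\otimes\cL\big).$$
\end{proposition}

\begin{proof}
We may assume $Z$ finitely generated. Then $Z$ maps to a hyperbolic module, so there is a morphism $\Lambda\to H^\infty$. It therefore suffices to prove the following claim, which also applies to $H^\infty$. \emph{Any two morphisms $\phi_0,\phi_1\colon Z'\to\Lambda$, with $Z'$ finitely generated and free, pull $\cL$ back to the same representation and induce the same map on homology.}

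Let $f$ be a standard basis vector of a hyperbolic plane in $\Lambda$, let $w$ be orthogonal to that plane, and let $a$ represent $\mu(w)$. The transvection
$$t(f,w,a)=1+f\otimes w-(f\otimes w)^*-f\otimes af$$
lies in $U(\Lambda)$, and it acts trivially on $\cL$. To see this, take $f'$ in a further plane. The transvections $t(f,w,a)$, $t(f',w,a)$ and $t(f+f',w,a)$ are conjugate. The third is the product of the first two and of some $t(f,cf',0)$, where $c=0$ if $a=0$. Apply this relation first with $a=0$ and then in general.

Choose a hyperbolic summand orthogonal to the images of $\phi_0$ and $\phi_1$, with Lagrangian $N=Z'\oplus Z'$. For $b\in\ZZ^2$ let $\sigma^b$ be the automorphism $(z,y)\mapsto(z,y+(b_1z,b_2z))$ of $Z'\perp N$, and let $\phi_i^b$ be the composite
$$Z'\to Z'\perp N\xrightarrow{\sigma^b}Z'\perp N\xrightarrow{\phi_i+\mathrm{incl}}\Lambda.$$
The kernel of $U(Z'\perp N)\to U(Z')$ is a central extension of $(N\otimes Z')_\pi$ by a subgroup of $\cE(N)$, and it is generated by transvections. So the pullback of $\cL$ comes from $U(Z')$. The maps $\sigma^b$ act trivially on the two layers of the kernel and on $U(Z')$, and unipotently on the coefficients. By the Hochschild--Serre spectral sequence they act unipotently on each homology group. Thus the map induced by $\phi_i^b$ is a polynomial function of $b$.

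Suppose that $b$ is primitive. An element of $SL_2(\ZZ)$, which lies in a perfect subgroup $SL_3(\ZZ)$ of $U(\Lambda)$, moves $b$ to $(1,0)$. Then $\phi_i^b$ sends a basis $z_j$ of $Z'$ to $e_j+\phi_i(z_j)$, where the $e_j$ are standard basis vectors. Transvections along the dual vectors $f_j$ move these images to vectors $e_j+\sum_l a_{jl}f_l$. The matrix $(a_{jl})$ represents the quadratic form of $Z'$. It is therefore unique up to adding $c-\epsilon \bar c^{\,t}$, and further transvections realize any such change. So all $\phi_i^b$ with $b$ primitive are conjugate, by elements that act trivially on $\cL$. A polynomial that is constant on primitive vectors is constant, and setting $b=0$ proves the claim.
\end{proof}

\section{Automorphisms of Poincar\'e chain complexes}\label{sec:linear}
We now extend Proposition \ref{prop:free} to chain complexes over $R=C_*(\Omega B;\QQ)$.

\subsection{Conventions}
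We work in $\infty$-categories, and chains are rational unless stated otherwise. Let $\cD$ be the category of local systems of chain complexes on $B$, or equivalently of $R$-modules, with the fiberwise tensor product. Put $\br{T}=C_*(B;T)$ and write $T[1]$ for the suspension. A \emph{coefficient system} on a category is a functor to chain complexes, and its homology is that of its colimit. Given a sequence of spaces $X_g$, we write $X$ for the Grothendieck construction over $(\mathbb N,\leq)$ and also for its realization. Compatible local systems on the $X_g$ then form a coefficient system on $X$.

A map is \emph{rationally acyclic} if its fibers are. This holds for a map of connected spaces that is onto on $\pi_1$ with locally finite kernel and is a rational isomorphism on the higher homotopy groups.

\subsection{A comparison lemma}
Consider a map $X\to X'$ over $\cH\to\cH'$, where $X\to\cH$ and $X'\to\cH'$ are left fibrations with simply connected fibers $\Phi$ and $\Phi'$. An \emph{arrow} is a morphism of coefficient systems covering such a map. Fix an arrow $V\to V'$ of connective $\cD$-valued systems over $\cH\to\cH'$. An arrow over $X\to X'$ is \emph{tensorial} if, in every finite range of degrees, it is built by extensions and retracts from the arrows
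\begin{equation}\label{eq:gen}
W\otimes_{R^{\otimes k}}\big(V^{\otimes k}\to V'^{\otimes k}\big),\qquad k\geq0,\quad W\text{ connective}.
\end{equation}
It is \emph{positive} if all $W$ can be taken $1$-connective.

\begin{lemma}\label{lem:compare}
Suppose that $\Omega\Phi\to\Omega\Phi'$, regarded as a map of functors on $X\to X'$, is the limit of a map of towers of principal fibrations. Suppose that the layers are $\Omega^\infty$ of positive tensorial arrows whose connectivity tends to infinity. Let $\cL$ be a local system of vector spaces on $\cH'$. If
$$\HH_*(\cH;V^{\otimes k}\otimes\cL)\to\HH_*(\cH';V'^{\otimes k}\otimes\cL)$$
is an isomorphism for all $k$, then so is $\HH_*(X;T\otimes\cL)\to\HH_*(X';T'\otimes\cL)$ for every tensorial arrow $T\to T'$.
\end{lemma}

\begin{proof}
Let $S$ be the arrow of reduced chains of $\Phi\to\Phi'$. Tensorial arrows are closed under tensor products, and $C_*(\Omega^\infty W)\simeq\Sym W$ naturally in $1$-connective $W$. The Eilenberg--Moore and bar constructions therefore show that the pullback of $S$ to $X\to X'$ is positive tensorial.

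For an arrow $T$, let $r(T)$ and $r_0(T)$ be the relative chains of $X\to X'$ and of $\cH\to\cH'$ with coefficients in $T\otimes\cL$. If $T$ is defined over the bases, there is a cofiber sequence
$$r_0(T\otimes S)\to r(T)\to r_0(T).$$
Assume that $r(T)$ is $m$-connective for all tensorial $T$; this holds for $m=0$. Let $T$ be as in \eqref{eq:gen}, so that $r_0(T)=0$. For $j\geq1$ the complex $r(T\otimes S^{\otimes j})$ is $(m+1)$-connective, while $r_0(T\otimes S^{\otimes j})$ is $j$-connective. Descending induction on $j$ shows that $r_0(T\otimes S)\simeq r(T)$ is $(m+1)$-connective. So the assumption holds for $m+1$.
\end{proof}

\subsection{Linear fillings}
Put $Q(T)=\br{S^2T}[-d]$. Fix $C_A\in\cD$ and a $(-1)$-cycle $\varphi_A$ in $Q(C_A)$. A \emph{linear filling} is a map $C_A\to C$ together with a null-homotopy $\varphi$ of the image of $\varphi_A$, such that the slant product
\begin{equation}\label{eq:PD}
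\Hom(C/C_A,W)\to\br{W\otimes C}[-d]
\end{equation}
is an equivalence for all $W$. Let $\varepsilon\colon C\to E$ be a map with fiber $V[n]$, where $V$ is connective. The inverse of \eqref{eq:PD} for $W=R$ restricts to an $\epsilon$-hermitian form $\lambda$ on $V$. Define $U(V)$ by the fiber sequence
\begin{equation}\label{eq:U}
U(V)\to\Aut(C,\varphi,\varepsilon)\to\Omega^{\infty+1}Q(E).
\end{equation}
The automorphisms are under $C_A$ and over $E$, and the second map records their effect on $\varepsilon_*\varphi$. Superscripts $\pm$ will denote eigenspaces of $*$.

\begin{lemma}\label{lem:U}
There is a natural map $x\colon U(V)\to\Omega^\infty\br{V\otimes V}$ such that $1+x$ identifies $\pi_0U(V)$ with $U(\pi_0V)$. Its skew part $U(V)\to\Omega^\infty\br{V\otimes V}^-$ is an equivalence on identity components.
\end{lemma}

\begin{proof}
By \eqref{eq:PD}, the endomorphisms $f$ of $C$ under $C_A$ and over $E$ form the space $\Omega^{\infty+d}\br{V[n]\otimes C}$. The difference $f_*\varphi-\varphi$ lies in the fiber of $Q(C)\to Q(E)$. Both of these map compatibly to $\br{V[n]\otimes E}[-d]$. Passing to fibers, the endomorphisms that preserve $\varphi$ as a lift of $\varepsilon_*\varphi$ form the fiber of
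$$\Omega^\infty\br{V\otimes V}\to\Omega^\infty\br{V\otimes V}^+,\qquad x\mapsto x+x^*+xx^*.$$
Here $x(f)=(f\otimes1)\varphi-\varphi$, so $x(ff')=x(f)+fx(f')$. On positive homotopy groups at $0$, the displayed map is the split surjection $x\mapsto x+x^*$. Both claims follow.
\end{proof}

We also write $H^g$ for the hyperbolic form on $R^{2g}$. Adding $H^g[n]$ to $C$ replaces $V$ by $V_g=V\oplus H^g$. Let $\Lambda$ be a quadratic module with $\Lambda\otimes\QQ=(\pi_0V,\lambda)$. Let $\cK_g(V)$ be the cover of $BU(V_g)$ corresponding to the image of $U(\Lambda\perp H^g)$. The $V_g$ form a coefficient system $V_\infty$ on $\cK(V)$.

\begin{theorem}\label{thm:linear}
For every rational local system $\cL$ on $\cK(V)$ with abelian monodromy and every $k\geq0$, orthogonal sum with $C$ induces an isomorphism
$$\HH_*\big(\cK(0);(H^\infty)^{\otimes k}\otimes\cL\big)\cong\HH_*\big(\cK(V);V_\infty^{\otimes k}\otimes\cL\big).$$
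\end{theorem}

\begin{proof}
Consider base change along $R\to\QQ\pi$. By Lemma \ref{lem:U} it is bijective on $\pi_0U(V_g)$, and its fiber is $\Omega^\infty$ of a retract of $V_g\otimes_R\tau_{\geq1}R\otimes_RV_g$. The Postnikov tower of $W$ shows that each arrow \eqref{eq:gen} is tensorial with respect to $\QQ\pi\otimes_RV_\infty$, and positive if $W$ is $1$-connective. So Lemma \ref{lem:compare} reduces us to the case $R=\QQ\pi$.

Choose a free module $Z_0$ that maps onto $\Lambda$. Extend $Z_0\otimes\QQ$ to a free resolution of $V$, and let $V^{(\bullet)}\to V$ be the associated simplicial module. With the form pulled back from $V$, each $V^{(q)}$ is the rationalization of a free quadratic module $Z_q$, the sum of $Z_0$ and a module with zero form. Replacing $E$ by $C/V^{(q)}[n]$ yields a simplicial group $U(V^{(\bullet)}_g)$ over $U(V_g)$. By Lemma \ref{lem:U} it is levelwise discrete.

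Let $J_q$ be the kernel of $\cE(V_g^{(q)})\to\cE(\pi_0V_g)$. By Lemma \ref{lem:hensel}, the map $U(V_g^{(q)})\to U(\pi_0V_g)$ is onto with kernel $\exp J_q^-$. On this kernel the skew part of $x$ is the logarithm. The realization of $J_\bullet^-$ is the identity component of $\Omega^\infty\br{V_g\otimes V_g}^-$. Hence $|U(V^{(\bullet)}_g)|\simeq U(V_g)$. The bar construction with coefficients in tensor powers commutes with realization, so it suffices to treat each $q$ separately.

The group in simplicial degree $q$ is the preimage of the image of $U(\Lambda\perp H^g)$. By Lemma \ref{lem:hensel}, its subgroup $U(Z_q\perp H^g)$ has the same image, and it meets $\exp J_q^-$ in a subgroup with Malcev completion $\exp J_q^-$. The latter group acts nilpotently on the coefficients. So the subgroup has the same homology, and Proposition \ref{prop:free} applies.
\end{proof}

Let $\Match_k$ be the sum of copies of $R^{\otimes k/2}$, one for each perfect matching of $\{1,\ldots,k\}$. The form $\lambda$ defines a \emph{contraction} from $V_\infty^{\otimes k}$ to the constant system $\Match_k$.

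\begin{corollary}\label{cor:contraction}
Contraction induces an equivalence $C_*(\cK(V);V_\infty^{\otimes k})\simeq C_*(\cK(V))\otimes\Match_k$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:linear} it suffices to treat $\cK(0)$. Let $W=R[2]^{\oplus k}$, and let $\cK'$ be the space of forms $P\in\cK(0)$ equipped with a map $\varepsilon\colon P\to W$. The map $\varepsilon_*\varphi\colon\cK'\to\Omega^\infty Q(W[n])$ has simply connected target and fiber $\cK(W[-1])$. By Theorem \ref{thm:linear}, the map
$$\cK'\to\cK(0)\times\Omega^\infty Q(W[n])$$
is thus a homology equivalence. It is equivariant for the scaling action of $(\QQ^\times)^k$ on $W$. On fiberwise chains over $\cK(0)$ it is the coalgebra map $\Sym(P[2]^{\oplus k})\to\Sym Q(W[n])$ determined by the form. Its summand of weight $(1,\ldots,1)$ is the contraction, shifted by $2k$.
\end{proof}

\section{Linearization of homotopy automorphisms}\label{sec:lin}
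This section relates $X_g=B\aut^\theta_\partial(M_g)$ to the spaces $\cK_g(V)$. Write $Y=M_g$ and $A=\partial Y$. Let $F$ be the fiber of $\ell\colon Y\to B$, which is $(n-1)$-connected, and put $\Lambda_g=\pi_n(F)$.

\subsection{Mapping class groups}
We normalize Thom spectra to have their Thom class in degree $-d$. By the uniqueness of the Spivak fibration, a $\theta$-structure amounts to a map to $B$ together with a degree one map $\rho\colon S^0\to Y^\theta/A^\theta$. Thus $\Omega X_g$ is the group of automorphisms of $(Y,\rho)$ under $(A,\partial\rho)$ and over $B$. Forgetting $\rho$ has fiber $\Omega^{\infty+1}Y^\theta$, whose homotopy groups are finite. Pushing $\rho$ forward to $B$ defines
$$\beta\colon X_g\to\Omega^\infty B^\theta.$$
Let $\Gamma_g\subseteq\pi_1X_g$ be the kernel of the induced homomorphism to $\pi_1(B^\theta,Y^\theta)$.

Regard $\cF=\Sigma^\infty_+F$ as a spectrum over $B$, and let $\bar\cF$ be the fiber of its augmentation. For a spectrum $W$ over $B$, let $\Gamma_c(W)$ be the spectrum of sections of $\ell^*W$ that vanish on $A$. Atiyah duality identifies it with $\colim_B(W\wedge\cF\wedge S^\theta)$. This gives the intersection form $\lambda$ on $\Lambda_g$ and an exact sequence
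$$\cE(\Lambda_g)\to\pi_0\Gamma_c(\bar\cF)\to\pi_1(B^\theta,Y^\theta).$$
The middle group is the ring of stable maps $f-1$, where $f\colon\cF\to\cF$ is under $A$ and preserves the augmentation. The first map is a ring homomorphism, and its kernel has square zero because it annihilates $\Lambda_g$. The second map is evaluation on $\rho$. For $f\in\pi_1X_g$ we call $f-1$ the \emph{stable class} of $f$; it maps to $\beta(f)$.

\begin{proposition}\label{prop:mcg}
There is a quadratic refinement of $\lambda$, natural for codimension zero embeddings, such that $\Lambda_g=\Lambda_0\perp H^g$. The stable classes of elements of $\Gamma_g$ are precisely the images of those $x$ with $1+x\in U(\Lambda_g)$.
\end{proposition}

\begin{proof}
We use the stable Hopf invariant \cite{CR,Kl}. For a stable map $f$ as above, the $\Sigma_2$-maps $(f\wedge f)\Delta$ and $\Delta f$ agree on geometric fixed points and after applying augmentations. Their difference is thus a section $h(f)$ of $(\bar\cF^{\wedge2})_{h\Sigma_2}$. No base point of $F$ is needed for this. With a base point it is the usual invariant, and the map from $F$ to the fiber of $\Omega^\infty\bar\cF\to\Omega^\infty(\bar\cF^{\wedge2})_{h\Sigma_2}$ is $(3n-2)$-connected. Since $3n-2>d$, the map $f$ comes from a self-map of $Y$ under $A$ and over $B$ if and only if $h(f)$ vanishes in
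$$\pi_0\Gamma_c\big((\bar\cF^{\wedge2})_{h\Sigma_2}\big)=\cE(\Lambda_g)/\{y-y^*\}.$$

The invariant is natural in the target. To compute it on $1+\sum u_i\otimes v_i$, we may therefore use the target $Y\vee\bigvee S^n$, with the $u_i$ the new spheres. Collapsing spheres shows that the component in $\Lambda_g\otimes\Lambda_g$ vanishes. It also shows that the $(u_i,u_i)$-component has the form $u_i\otimes\mu(v_i)u_i$ for a function $\mu$. The other components are detected by symmetrization, that is, by evaluating $(f\otimes f)\Delta-\Delta f$ on the fundamental class. They are $u_i\otimes v_i$ and $u_i\otimes\lambda(v_i,v_j)u_j$. Hence $h(1+x)$ is given by \eqref{eq:o}.

Symmetrization and naturality for maps between the new spheres show that $\mu$ is a quadratic refinement of $\lambda$. It vanishes on the standard spheres of $S^n\times S^n$, because their Atiyah duals are actual collapse maps.

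If $f\in\Gamma_g$, the stable classes of $f$ and $f^{-1}$ lift to $\cE(\Lambda_g)$. A lift $x$ of the first has $o(x)=0$, and $1+x$ is invertible. Conversely, an element of $U(\Lambda_g)$ is realized by a self-map that preserves $\rho$. This map is a stable equivalence on the simply connected fibers $F$, hence an equivalence.
\end{proof}

\begin{lemma}\label{lem:locfin}
The elements of $\pi_1X_g$ with torsion stable class form a locally finite group.
\end{lemma}

\begin{proof}
Local finiteness is closed under extensions, and $\beta$ takes torsion values on these elements. So we may restrict to $\Gamma_g$. A torsion stable class maps $\Lambda_g$ into its torsion subgroup, which lies in the radical of $\lambda$. Hence a product of three torsion classes from $\cE(\Lambda_g)$ vanishes, and the corresponding stable maps form a nilpotent torsion group.

Up to a finite kernel, the elements with stable class zero form the orbit of the identity under $\pi_1\Gamma_c((\bar\cF^{\wedge2})_{h\Sigma_2})$. This action commutes with precomposition by such elements, so the orbit map is a homomorphism. Its image is the cokernel of the map from $\pi_1\Gamma_c(\bar\cF)$. Rationally that map is symmetrization, so the cokernel is torsion.
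\end{proof}

\begin{lemma}\label{lem:beta}
The image of $\beta\colon\pi_1X\to\pi_1B^\theta$ spans $\HH_{d+1}(B;\QQ)$. If $\theta$ comes from $BSO$ and $\ell$ is a structure on the normal bundle, then $\beta$ is onto, already on diffeomorphisms.
\end{lemma}

\begin{proof}
Let $M\to B'\to B\times_{BSG}BSO(d)$ be a factorization with $n$-connected first map, and let $\theta'$ be the resulting tangential structure. By \cite[Theorem 1.5]{GRW}, the map $B\Diff_\partial^{\theta'}(M_\infty)\to\Omega^\infty_0MT\theta'$ is acyclic, hence onto on $\pi_1$.

For the first claim take the Moore--Postnikov factorization. After fiberwise rationalization over $B$, the target is the product of $B$ with Eilenberg--Mac Lane spaces, one for each Pontryagin or Euler class. One obtains $B'$ by omitting the factors for those classes of degree at most $n$ whose values on $M$ come from $B$. So $\HH_*(B';\QQ)\to\HH_*(B;\QQ)$ is onto.

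For the second claim take $B'=B\times_{BSO}BSO(d)$. The obstruction to lifting a class from $\pi_1B^\theta$ to $\pi_1MT\theta'$ is the Euler characteristic of a closed $(d+1)$-manifold, which is zero.
\end{proof}

\subsection{The fiber of linearization}\label{sec:tower}
We need some flexibility in the notion of boundary. A \emph{quadratic coalgebra} is an object $C\in\cD$ with a map $\varepsilon\colon C\to\QQ$ and a section $\Delta$ of $1\otimes\varepsilon\colon S^2C\to C$. Let $\bar C$ be the fiber of $\varepsilon$. Then $1\otimes\varepsilon$ has fiber $S^2\bar C$. The fiberwise chains $C(T)$ of a space $T$ over $B$ are an example.

A \emph{boundary condition} consists of the following data.
\begin{itemize}
\item A space-valued functor $\mathsf A$ on spaces over $B$ with simply connected rational fibers. It must preserve those pullbacks and limits of towers that stay in this category.
\item A quadratic coalgebra $C_A$ and a natural map $\mathsf A(T)\to\map(C_A,C(T))$ that induces equivalences $\mathsf A(\Omega^\infty W)\simeq\Omega^\infty\Hom(C_A,W)$.
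\item A $(d-1)$-cycle $[A]$ in $\br{C_A}$.
\end{itemize}
A closed oriented $(d-1)$-manifold $A$ over $B$ gives one, with $\mathsf A=\map_{/B}(A,-)$. A \emph{filling} is a space $Y$ with a point $a\in\mathsf A(Y)$ and a null-homotopy $[Y]$ of $a_*[A]$. Its \emph{linearization} is $(C,\varphi,\varepsilon)$, where $C=C(Y)$ and $\varphi=\Delta[Y]$. We call it \emph{Poincar\'e} if \eqref{eq:PD} is an equivalence. A \emph{gluing} is a pushout along a map from the boundary to a fixed object, followed by restriction to another boundary condition on that object. It includes a homology between the two cycles.

\begin{proposition}\label{prop:tower}
Let $Y$ be a Poincar\'e filling with $(n-1)$-connected fibers. The fiber over the identity of $\Aut(Y)\to\Aut(C,\varphi,\varepsilon)$ is the limit of a tower of principal fibrations with layers
$$\Omega^{\infty+d+1}\br{S^2\bar C\otimes\bar C}\quad\text{and}\quad\Omega^{\infty+d-1}\br{\LL^k(\bar C[-1])\otimes C},\quad k\geq3,$$
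where $\LL^k$ is the $k$-th Lie power. The tower is natural for equivalences and gluings. With $\bar C=V[n]$, its layers are positive tensorial.
\end{proposition}

\begin{proof}
We factor linearization through quadratic coalgebras. Fix $C_A\to C\to\QQ$ and $[Y]$. The choices of $\Delta$ form a torsor under $\Hom(C/C_A,S^2\bar C)$, and the choices of $\varphi$ form a torsor under $Q(\bar C)$. The map $\Delta\mapsto\Delta[Y]$ is affine. By \eqref{eq:PD} its fiber is $\Omega^{\infty+d}\br{S^2\bar C\otimes\bar C}$. Looping gives the first layer.

For a simply connected rational space $F$, let $P_2F$ be the space of maps of quadratic coalgebras $\QQ\to C_*(F)$. Given a base point, this is the fiber of the rational Hopf invariant. So it is the second stage of the rational Goodwillie tower of the identity. That tower converges, and $P_kF\to P_{k-1}F$ is naturally principal with fiber $\Omega^{\infty-1}\LL^k(\bar C_*(F)[-1])$; see \cite{Go,He}.

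For a fibration $T\to Y$ with a section, let $\Gamma(T)$ be the space of sections that agree with the given one on $a$, as lifts of $a$ to $\mathsf A(T)$. By the axioms, $\Gamma$ preserves fiber sequences and limits of towers, and it sends the pullback of $\Omega^\infty W$ to $\Omega^\infty\Hom(C/C_A,W)$. Apply $\Gamma$ to the fiberwise Goodwillie tower of $Y\times_BY\to Y$, pointed by the diagonal. The limit is the space of endomorphisms of $(Y,a)$. The second stage is the space of endomorphisms of the quadratic coalgebra $C$ under $C_A$. Restrict this tower to the first layer, and use \eqref{eq:PD} to obtain the remaining layers.

A gluing extends sections by the given section, naturally in $T$. The slant products \eqref{eq:PD} are defined for all fillings, Poincar\'e or not, and commute with both steps of a gluing. So the map on layers is the one induced by the map on $C$. Finally, $C$ is an extension of $\QQ$ by $V[n]$. All tensor powers of $V$ therefore occur with a shift of at least $n-2\geq1$.
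\end{proof}

Apply this to the fiberwise rationalization $Y_\QQ$ of $M_g$ over $B$. The space of choices of $[Y]$ is contractible, because $\HH_j(Y)=0$ for $j\geq d$. Let $\widehat X_g$ and $\cH_g$ be the covers of $B\Aut(Y_\QQ)$ and $B\Aut(C,\varphi,\varepsilon)$ that correspond to the images of $\pi_1X_g$. We obtain
$$X_g\to\widehat X_g\to\cH_g.$$
The first map is rationally acyclic, by Lemma \ref{lem:locfin} and the finiteness of $(Y,A)$. The second has simply connected fibers, described by Proposition \ref{prop:tower}.

\subsection{The stable homology of the linearization}
Put $\cB=\Omega_0^{\infty+d}C_*(B)$. By \eqref{eq:U} there is a map $\cH_g\to\cB$, which rationalizes $\beta$. The quotient of $\pi_1\cH_g$ by the image of $\Gamma_g$ is abelian and maps to $\pi_1\cB$ with torsion kernel. Let $\cB_g(M)$ be the pullback of its classifying space along $\cB\to B\pi_1\cB$. By Lemma \ref{lem:beta}, $\cB(M)\to\cB$ is a rational equivalence of simple spaces.

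\begin{lemma}\label{lem:fiber}
The space $\cK_g(V)$, formed with $\Lambda=\Lambda_0$, maps to the fiber of $\cH_g\to\cB_g(M)$. This map is a homology isomorphism for all rational coefficients pulled back from $\cH_g$.
\end{lemma}

\begin{proof}
Symmetrization maps $\pi_1\Hom(C/C_A,\bar C)$ onto $\pi_1Q(\bar C)=\pi_1Q(C)$. So an element of $\pi_1\cH_g$ is determined by its rational stable class. By Proposition \ref{prop:mcg}, the groups $\Gamma_g$ and $U(\Lambda_g)$ thus have the same image in $\pi_1\cH_g$. It follows that $\cK_g(V)$ covers the fiber, with deck group generated by $\pi_2\cB$. These deck transformations come from the action of $\Omega\cB$, so they are homotopic to the identity over $\cH_g$. They are represented by elements $1+z$ with $z^2=0$, and so have finite order by Lemma \ref{lem:hensel}(2).
\end{proof}

Let $\GW$ be the rationalized identity component of the Grothendieck--Witt space of $d$-dimensional symmetric Poincar\'e complexes over $\ZZ[\Omega B]$. We use three known facts.
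\begin{itemize}
\item After inverting $2$, Grothendieck--Witt theory is the sum of $L$-theory and the invariant part of $K$-theory \cite{Nine}.
\item For $\ZZ$-algebras, quadratic and symmetric $L$-theory agree after inverting $2$ \cite{Ra}. Quadratic $L$-theory of a connective ring depends only on $\pi_0$ \cite{WW}.
\item The quadratic Grothendieck--Witt space of a connective ring is the group completion of the space of unimodular quadratic forms on finitely generated projective modules \cite{HS}.
\end{itemize}
In particular, $\pi_j\GW=K_j^+(B)\oplus (L_{j+d}(\ZZ\pi)\otimes\QQ)$ for $j>0$.

\begin{proposition}\label{prop:H}
There is a rational homology equivalence $\cH\to\GW\times\cB$. On $X$, its first component is given by the symmetric complex of $Y\cup_A-M$. Moreover, contraction induces $C_*(\cH;V_\infty^{\otimes k})\simeq C_*(\cH)\otimes\Match_k$.
\end{proposition}

\begin{proof}
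Repeat the definition of $B\Aut(C,\varphi,\varepsilon)$ with integral chains and with $\br{C\otimes C}^{h\Sigma_2}$ in place of $\br{S^2C}$. Let $\cH_g^\ZZ$ be the cover corresponding to the preimage of $\pi_1\cH_g$. It receives a map from $X_g$, so $\cH^\ZZ_g\to\cH_g$ is onto on $\pi_1$. It is a rational isomorphism on higher homotopy groups, since Tate cohomology of $\Sigma_2$ is killed by $2$. The kernel on $\pi_1$ is locally finite by the argument of Lemma \ref{lem:locfin}, with chain maps in place of stable maps. So the map is rationally acyclic.

Closing up with $-M$ defines $\cH^\ZZ\to\GW$, and hence $\cH\to\GW$. The classifying space of the quadratic form $H^g$ over $\ZZ[\Omega B]$ maps compatibly to $\cH_g^\ZZ$ and to $\cK_g(0)$. The latter map is rationally acyclic, since the kernel on $\pi_1$ is abelian and torsion. The facts above and the group completion theorem show that $\cK(0)\to\GW$ is a homology equivalence. By Theorem \ref{thm:linear} and Lemma \ref{lem:fiber}, so is the map to $\GW$ from the fiber of $\cH\to\cB(M)$. This gives the first claim. The last follows by applying Corollary \ref{cor:contraction} to the same fibers.
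\end{proof}

\section{Graph complexes with coefficients in mapping spaces}\label{sec:graph}
In this section we compute the non-linear contribution in an algebraic model that is functorial in $B$.

\subsection{The Lie model}
Let $\cM=\coprod_gBU(H^g)$ be the space of hyperbolic forms over $R$. Let $\cU$ be the space of pairs $(L,\omega)$, with $L$ a Lie algebra in $\cD$ and $\omega$ a $(d-2)$-cycle in $\br L$, that are equivalent to
$$\Big(\LL(H^g[n-1]),\ \sum_i[e_i,f_i]\Big)$$
for some $g$. It is symmetric monoidal under coproduct of Lie algebras and sum of cycles.

By Quillen's theorem \cite{Q}, $L$ models a space over $B$ with a section. Its reduced chains are $P[n]$ for a free $R$-module $P$. The Hurewicz map $L[1]\to P[n]$ lifts naturally to the fiber of the reduced diagonal. Since $\br P$ is concentrated in degree $0$, the cycle $\omega$ thereby determines a point of $\Omega^\infty Q(P[n])$. This defines a monoidal map $\cU\to\cM$, with a monoidal section given by free Lie algebras. Let $\Phi(P)$ denote its fiber.

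Suppose that $B$ is finite, so that $\br W=\Hom(D,W)$ for some $D\in\cD$. Assign to $T$ the space of pairs consisting of a section and a $(d-2)$-cycle in $\br L$, where $L$ is the resulting Lie model. This is a boundary condition, with $C_A=\QQ\oplus D[d-1]$, the second summand primitive, and $[A]=\mathrm{id}_D$. The points of $\cU$ give Poincar\'e fillings. The choice of $[Y]$ contributes the same factor $\Omega^{\infty+d}C_*(B)$ to the space of fillings and to the space of their linearizations. Apart from this factor, linearization is the map $\cU\to\cM$. So Proposition \ref{prop:tower} describes $\Omega\Phi(P)$.

Let $\cI$ be the action category of $\cM$ on itself, in which a morphism is an inclusion $P\to P\perp P'$. It has an initial object. The fibers $\Phi$ form a functor from $\cI$ to pointed spaces, with colimit $\cU\dquot\cM$.

\begin{lemma}\label{lem:I}
Contraction induces an equivalence $\colim_\cI P^{\otimes k}\simeq\Match_k$.
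\end{lemma}

\begin{proof}
For a coefficient system $T$ on $\cI$ we have $\colim_\cI T=\QQ\otimes_{C_*(\cM)}C_*(\cM;T)$. The class of $H$ maps to $1\in\QQ$, so we may first invert it. This replaces $C_*(\cM;T)$ by stable homology. Now use Corollary \ref{cor:contraction} for quadratic modules over $\QQ\pi$.
\end{proof}

Given finitely many vertices $v$ with sets of half-edges $h(v)$, a matching of the half-edges defines a graph $G$. The space $\map(G,B)$ is the homotopy orbit space of $(\Omega B)^{\text{vertices}}$ acting on $(\Omega B)^{\text{edges}}$. The lemma thus gives
\begin{equation}\label{eq:graphs}
\colim_{\cI}\ \bigotimes_v\br{P^{\otimes h(v)}}\simeq\bigoplus_{\text{matchings}}C_*(\map(G,B)),
\end{equation}
naturally in $B$.

\begin{theorem}\label{thm:graph}
The space $\cU\dquot\cM$ has homology generators $\cG_*(B)$.
\end{theorem}

\subsection{Aspherical spaces}
We first prove the theorem for $B=B\pi$, by a map that is natural in the group $\pi$. In this case $\cI$ is an ordinary category.

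The homotopy Lie algebra $\mathfrak g(P)$ of $\Phi(P)$ consists of the equivariant derivations of $\LL(P[n-1])$ that have positive degree and annihilate $\omega$. Indeed, evaluation at $\omega$ is the bracket map, which is onto. The exact sequence of $\Sigma_k$-modules in \cite[\S6.2]{BM} identifies its kernel:
$$\mathfrak g(P)=\bigoplus_{k\geq3}\Lie((k))\otimes_{\Sigma_k}\br{P[n-1]^{\otimes k}}[2-d].$$
Here $\Lie((k))$ is the cyclic Lie operad. As in \cite[\S6.2]{BM}, the bracket composes two operations along a pair of legs, which it contracts using $\lambda$.

\begin{lemma}
The Lie model of $\Phi(P)$ is equivalent to $\mathfrak g(P)$ with zero differential, naturally in $(\pi,P)$.
\end{lemma}

\begin{proof}
Multiplying $\omega$ by $4$ gives an automorphism of $\cU\to\cM$ and its section. On $\cM$ it is naturally isomorphic to the identity, through multiplication by $2$. So the functor $\Phi$ acquires an automorphism. After inverting it if necessary, it acts on $\mathfrak g(P)$ by $2^w$ in degree $w(n-1)$, and all other degrees vanish.

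Consider the full subcategory of complexes with an automorphism whose homology has this form. Ext groups over $\QQ[t^{\pm1}]$ between modules with different eigenvalues vanish. Hence the mapping spaces of this subcategory are discrete, and homology is a symmetric monoidal equivalence onto a category of graded vector spaces. A diagram of Lie algebras in it is therefore equivalent to its homology.
\end{proof}

Let $\Gr_r$ be the category of connected graphs of rank $r\geq2$ with all valences at least $3$. Its morphisms are isomorphisms and forest collapses, and its realization is $B\Out F_r$ \cite{CV}. Put
$$\Lie(G)=\bigotimes_v\Lie((h(v)))\otimes\mathrm{sgn}\,[3-|h(v)|].$$
For every functor $T$ from $\Gr_r$ to complexes,
\begin{equation}\label{eq:lim}
\lim_{\Gr_r}T\simeq\bigoplus_{G}\big(\Lie(G)\otimes T(G)\big)^{\Aut G},
\end{equation}
where the differential on the right includes the sum over edge contractions. To see this, decorate each vertex of a graph by the Koszul resolution of the cyclic commutative operad \cite{GK}. This gives a resolution of the constant functor $\QQ$ by the projective functors $\QQ[\Gr_r(G,-)]\otimes_{\Aut G}\Lie(G)^\vee$; compare \cite{CoV}. Mapping it to $T$ yields \eqref{eq:lim}.

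We apply this to the functors
$$T_P(G)=\bigotimes_v\br{P[n]^{\otimes h(v)}}[-d],\qquad T_B(G)=C_*(\map(G,B))[d(r-1)].$$
Collapses act on $T_P$ through $\lambda$, and on $T_B$ by the inverse of pullback. Note that $\cG_*(B)$ is the homology of $W=\bigoplus_r\lim_{\Gr_r}T_B$.

A Chevalley--Eilenberg chain of $\mathfrak g(P)$ is a collection of decorated vertices. Summing over all matchings that produce a connected graph of rank $r$ gives a map
\begin{equation}\label{eq:kontsevich}
C_*^{CE}(\mathfrak g(P))\to\lim_{\Gr_r}T_P.
\end{equation}
It is a chain map, because a bracket followed by a matching is the same as a matching with a chosen edge between distinct vertices. This is Kontsevich's observation; see \cite[\S9]{BM}.

Next we contract all edges, coherently in $G$. For a subgraph $F\subseteq G$ that contains every vertex, consider the groupoid $\pi^{\text{edges}(F)}\dquot\pi^{\text{vertices}}$ of $\pi$-bundles on $F$. Let $\Psi(G,F)$ be its bar complex with coefficients in one factor $P[n]$ for each half-edge outside $F$, shifted by $-d\chi(F)$. The form $P[n]\otimes P[n]\to\QQ\pi[d]$ defines maps $\Psi(G,F)\to\Psi(G,F')$ for $F\subseteq F'$. They commute with the quasi-isomorphisms $\Psi(G/F_0,F/F_0)\to\Psi(G,F)$ given by pulling back bundles, for forests $F_0\subseteq F$. For forests $F$ we obtain
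$$T_P(G/F)\xleftarrow{\ \simeq\ }\Psi(G,F)\longrightarrow\Psi(G,G)=T_B(G),$$
a diagram of functors on the twisted arrow category of $\Gr_r$. The left map is passage to coinvariants. It is an equivalence because $P$ is free. The projection $(G,F)\mapsto G/F$ is a localization, so the diagram descends to a natural transformation $T_P\to T_B$. All of this is natural in $(\pi,P)$.

Composing with \eqref{eq:kontsevich} gives a map $\kappa$ from $C_*(\cU\dquot\cM)=\colim_\cI C_*^{CE}(\mathfrak g(P))$ to $W$. Its adjoint $\cU\dquot\cM\to\Omega^\infty W$ induces on chains the coalgebra map to $\Sym W$ with linear part $\kappa$. Filter the source by word length and the target by the total number of vertices in \eqref{eq:lim}. The associated graded of $\Sym W$ is a sum over all graphs, connected or not. The associated graded map is \eqref{eq:graphs}, tensored with the Lie decorations and divided by the finite symmetry groups. So it is an equivalence, which proves the theorem for $B\pi$.

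\subsection{General spaces}
Write $B=|B\pi_\bullet|$, where $\pi_\bullet$ is the Kan loop group. The description of $\map(G,B)$ as a homotopy orbit space shows that it commutes with this realization. By \eqref{eq:lim}, so does the connective complex $W$, and hence so does $\Omega^\infty W$.

It remains to check the same for $C_*(\cU\dquot\cM)$. With $P'=P[n-1]$, the space $\Omega\Phi(P)$ is naturally the fiber of
$$\Omega^{\infty+d-2}\br{\LL^{\geq2}P'\otimes P'}\simeq\Omega^\infty\Hom(P',\LL^{\geq2}P')\longrightarrow\Omega^{\infty+d-2}\br{\LL^{\geq3}P'},$$
the map that records the change in $\omega$. Both spaces are simply connected. By the Eilenberg--Moore and bar constructions, $C_*(\Phi(P))$ is in each range of degrees naturally a finite extension of shifted retracts of functors $\bigotimes_v\br{P^{\otimes h(v)}}$. By \eqref{eq:graphs}, their colimits over $\cI$ commute with the realization. This completes the proof of Theorem \ref{thm:graph}. \qed

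\section{The stable homology of homotopy automorphisms}\label{sec:aut}
We first map the automorphisms of a handlebody to the Lie model. We then show that handles above the middle dimension make no difference.

\begin{proposition}\label{prop:handlebody}
If $M$ has only handles of index at most $n$, there is a rational homology equivalence $\widehat X\to\cH\times(\cU\dquot\cM)$ over $\cH$.
\end{proposition}

\begin{proof}
The construction below is natural in $B$ under $M$ and commutes with filtered colimits. So we may assume that $B$ is finite.

Let $N\subseteq M$ be the union of the handles of index less than $n$. Let $M^+$ be the double of $M$ with the interior of the second copy of $N$ removed, so that $\partial M^+=\partial N$. The pair $(N,\partial N)$ is $n$-connected, so $\partial N\to N$ has an $(n-1)$-connected homotopy section $s$. The space $\partial N\cup_sB$ over $B$ has a section and $(n-1)$-connected fibers. Its Lie model $L$ is $(n-1)$-connective, so the fiber of the Hurewicz map from $L[1]$ to the reduced chains is $(d-1)$-connective. The class $[\partial N]$ dies in $B$, and therefore lifts to a $(d-2)$-cycle $\omega$ in $\br L$. We obtain a gluing
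$$Y\longmapsto Y\cup_{\partial M}(M^+\setminus\operatorname{int}M)\cup_sB,$$
followed by fiberwise rationalization, with values in pairs $(L,\omega)$.

We check that it lands in $\cU$. Let $c_i$ be the cores of the second copies of the $n$-handles, with their attaching maps deformed into $s(N)$. Let $S_i$ be the doubled cocores. Since $M^+\simeq M\vee\bigvee S_i$, the chain complex of $(M^+,s(N))$ is equivalent to the free module on the $c_i$ and $S_i$ in degree $n$. So $M^+\cup_sB$ has a free Lie model on these classes. The Poincar\'e dual of $S_i$ in $\HH^n(M^+,\partial M^+;\QQ\pi)$ takes the value $\pm\delta_{ij}$ on $c_j$ and vanishes on every $S_j$. Hence the image of $\omega$ is $\sum\pm[c_i,S_i]$ plus terms involving only the $S_i$. This form is hyperbolic over $\QQ\pi$. A summand $S^n\times S^n$ can be slid into a collar of $\partial M^+$, where it adds a hyperbolic plane. So the gluing commutes with stabilization.

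We now have a map from $\widehat X\to\cH$ to the left fibration over $\cH\times\cI$ with fibers $\Phi(P)$. The arrow $V_\infty\to P$ preserves the forms, by naturality of \eqref{eq:PD}. Proposition \ref{prop:H} and Lemma \ref{lem:I} thus show that
$$C_*(\cH;V_\infty^{\otimes k})\to C_*(\cH)\otimes\colim_\cI P^{\otimes k}$$
is an equivalence. Proposition \ref{prop:tower} and Lemma \ref{lem:compare} finish the proof.
\end{proof}

For general $M$, let $M'\subseteq M$ be the union of the handles of index at most $n$. We arrange that it meets $\partial M$ in a disk, where both manifolds are stabilized. The map $M'\to B$ is again $n$-connected. Primes will indicate objects associated with $M'$.

\begin{proposition}\label{prop:indep}
Let $\cL$ be a rational local system on $\cH$ with abelian monodromy. Suppose that $\cL$ is constant or that $\pi_1\cH'\to\pi_1\cH$ is onto. Then $\cH'\to\cH$ and $\widehat X'\to\widehat X$ induce isomorphisms on homology with coefficients in $\cL$.
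\end{proposition}

\begin{proof}
Consider $\cH'\to\cH$ over $\cB(M')\to\cB(M)$, with coefficients in $V_\infty'^{\otimes k}\otimes\cL\to V_\infty^{\otimes k}\otimes\cL$. By Lemma \ref{lem:fiber} and Theorem \ref{thm:linear}, both fibers have the homology of $\cK(0)$, compatibly. If $\cL$ is constant, this homology is detected by the map to $\GW$ and by contraction. So the monodromy is trivial, and the map of bases is a rational equivalence. In the other case the map of bases is rationally acyclic. Either way, $\cH'\to\cH$ is a homology isomorphism with these coefficients. Now apply Proposition \ref{prop:tower} and Lemma \ref{lem:compare}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:theta}(1)]
Theorem \ref{thm:graph} and Proposition \ref{prop:handlebody} give a map $\widehat X'\to K(\cG_*(B))$. It extends over $\widehat X$ by Proposition \ref{prop:indep}. Together with Proposition \ref{prop:H}, these results show that
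\begin{equation}\label{eq:final}
X\to\widehat X\to\GW\times\cB\times K(\cG_*(B))
\end{equation}
is a rational homology equivalence.
\end{proof}

\section{Block diffeomorphisms}\label{sec:block}
In this section $\theta\colon B\to BSO$ and $\widetilde X_g=B\tDiff{}^\theta_\partial(M_g)$, while $X_g$ is formed with the underlying spherical fibration. We use surgery to cancel the $L$-groups in \eqref{eq:final}.

\subsection{The surgery obstruction of a family}
A point in the fiber of $\widetilde X_g\to X_g$ is a homotopy equivalence to $M_g$ together with a trivialization of its normal invariant. By Quinn's surgery fibration \cite{Qu}, \cite[\S17A]{Wall}, the surgery obstruction is an isomorphism
\begin{equation}\label{eq:surgery}
\pi_j(X_g,\widetilde X_g)\cong L^s_{d+j}(\ZZ\pi),\qquad j\geq2.
\end{equation}

Model $\Omega^\infty B^\theta$ by the $\Delta$-set whose $k$-simplices are $(d+k)$-dimensional $\theta$-manifold ads over $\Delta^k$ with remaining boundary $\Delta^k\times\partial M$. Then $\widetilde X_g$ is a component of the subcomplex of ads diffeomorphic to $\Delta^k\times M_g$, and the inclusion represents $\beta$. Let $\mathbf L$ be the space of $d$-dimensional symmetric Poincar\'e ads over $\ZZ\pi$. Closing up with $-M$ and taking chains defines maps $\sig$ from $\Omega^\infty B^\theta$ and from $X_g$ to $\mathbf L$, which agree on $\widetilde X_g$. The difference
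$$\sigma=\sig\circ\beta-\sig\colon X_g\to\mathbf L$$
is thus canonically null on $\widetilde X_g$. The trace of a surgery on $S^n\times S^n$ makes these data compatible with stabilization.

The map $\sigma$ has two properties that we need. First, on $\pi_j(X_g,\widetilde X_g)$ it is the difference between the symmetric signatures of the source and target of a normal map. By \cite{Ra} this is the symmetrization of \eqref{eq:surgery}, so it is a rational isomorphism for $j\geq2$. Second, the ads arising from $X_g$ are constant. So $\sig$ on $X$ is rationally the $L$-theory component of the map to $\GW$ in \eqref{eq:final}; see \cite{Nine}. We may therefore replace that component by $\sigma$, and \eqref{eq:final} remains a rational homology equivalence.

\subsection{The fundamental group}
Let $\widetilde\Gamma$ be the image of $\pi_1\widetilde X\to\pi_1X$, and let $X^\circ\to X$ be the corresponding cover. We begin with the handlebody $M'$.

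\begin{lemma}\label{lem:collar}
For every $g$, each coset in $\pi_1X'/\widetilde\Gamma'$ contains an automorphism supported outside $M'_g$. Consequently $\widetilde\Gamma'$ is normal with abelian quotient.
\end{lemma}

\begin{proof}
After increasing $g$, we may represent the coset by $f\in\pi_1X'_g$. This comes with a normal cobordism to the identity. The collar $Z=\partial M'_g\times I$ is connected with fundamental group $\pi$. By Wall realization, the obstruction of the normal cobordism in $L^h_{d+1}(\ZZ\pi)$ is realized on $Z$. The difference is an $h$-cobordism, whose torsion is also realized on $Z$. So, up to a $\theta$-diffeomorphism, $f$ is the union of the identity of $M'_g$ and a homotopy equivalence $Z_1\to Z$ that is normally cobordant to the identity relative to the boundary.

Manifolds that are bordant relative to their boundary, with $n$-connected structure maps and equal Euler characteristics, are stably diffeomorphic compatibly with the structures. See \cite[Theorem 2]{Kreck}, or \cite[Theorem 1.5]{GRW} on $\pi_0$. Apply this to $Z_1$ and $Z$ over $Z$. After stabilization, $Z_1\to Z$ becomes an automorphism of $Z\#^hS^n\times S^n$, as required. The last claim follows because such a representative commutes with $\pi_1X_g'$.
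\end{proof}

\begin{proposition}\label{prop:cover}
The space $X^\circ$ admits a rational homology equivalence to
$$K(\widetilde W)\times\prod_{j\geq2}K(L_{d+j}(\ZZ\pi)\otimes\QQ,j)$$
with second component $\sigma$, where $\widetilde W$ is the graded vector space \eqref{eq:block}.
\end{proposition}

\begin{proof}
The map $\Lambda'_g\to\Lambda_g$ is onto. So $\pi_1\cH'\to\pi_1\cH$ is onto, by Lemma \ref{lem:hensel}(1), Proposition \ref{prop:mcg} and Lemma \ref{lem:beta}. By Lemma \ref{lem:collar}, the image of $\widetilde\Gamma$ in $\pi_1\cH=\pi_1\widehat X$ is then normal with abelian quotient $\Pi$. The map from $X^\circ$ to the corresponding cover of $\widehat X$ is rationally acyclic. By Proposition \ref{prop:indep}, the homology of that cover is
$$\HH_*(\widehat X;\QQ\Pi)\cong\HH_*(X';\QQ\Pi).$$
The group $\Pi$ acts trivially on the right-hand side. Indeed, a representative as in Lemma \ref{lem:collar} gives a map $X'_g\times S^1\to X'$. This lifts to a homotopy between the inclusion of the part of the cover over $X_g'$ and its translate.

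Zeeman's comparison theorem now applies to \eqref{eq:final} over $B\Pi\to B(\Pi\otimes\QQ)$. It shows that $X^\circ$ has the same homology generators as $X$ in degrees at least $2$. In degree $1$ the generators are the span of $\widetilde\Gamma$.

It remains to identify this span. The map $\sigma$ vanishes on $\widetilde\Gamma$, and diffeomorphisms are simple. So the span lies in $\HH_{d+1}(B;\QQ)\oplus\HH_1(\pi;\QQ)$. It maps onto the first summand by Lemma \ref{lem:beta}. Dragging a summand $S^n\times S^n$ along a suitably framed loop $\gamma$ gives a $\theta$-diffeomorphism with class $\pm2[\gamma]$ in $K_1\otimes\QQ$. Its class in $\HH_{d+1}(B;\QQ)$ comes from a circle, so it vanishes. Hence the span is the whole sum.
\end{proof}

\subsection{Proofs of the remaining statements}
\begin{proof}[Proof of Theorem \ref{thm:theta}(2)]
Let $K_L$ be the second factor in Proposition \ref{prop:cover}. The null-homotopy of $\sigma$ gives a map over $X^\circ$ from $\widetilde X$ to the fiber of $\sigma\colon X^\circ\to K_L$. The fiber $\mathcal S$ of $\widetilde X\to X^\circ$ is connected. By \eqref{eq:surgery} it has abelian fundamental group, and $\mathcal S\to\Omega K_L$ is rationalization on all homotopy groups. In particular $\pi_1\mathcal S$ acts trivially on the rational homology of the universal cover, so $\mathcal S\to\Omega K_L$ is a rational homology equivalence. Hence $\widetilde X$ has the rational homology of the fiber of $\sigma$. Since $K_L$ is simply connected, Proposition \ref{prop:cover} shows that this fiber has homology generators $\widetilde W$.
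\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plain}]
Let $M\to B\xrightarrow{\theta}BSG$, respectively $M\to B\xrightarrow{\theta}BSO$, be the Moore--Postnikov factorization with $n$-connected first map. The fiber of $\theta$ has no homotopy in degrees $\geq n$, and $(M_g,\partial M_g)$ has cells only in those degrees. So the space of $\theta$-structures relative to the boundary is contractible, and Theorem \ref{thm:theta} applies. This proves (2).

In case (1), the map from $B$ to the $(n-1)$-st Postnikov section of $M$ has a simply connected fiber with finite homotopy groups. It therefore induces an isomorphism on $\pi_0\ZZ[\Omega B]$ and a rational equivalence on $\ZZ[\Omega B]$. Such a map is an isomorphism on each summand of \eqref{eq:aut}; for $K$-theory see \cite{Wald}.
\end{proof}

\end{document}
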